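\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Uniqueness of Dirac ground states]
{Uniqueness of ground states to the\\ nonlinear Dirac equation in $\R^n$, $n\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirac equation with unit mass and scalar self-interaction $(\bar\psi\psi)^\sg$ has exactly one ground state, that is, exactly one standing wave of Soler's form with both radial components positive. This holds in every dimension $n\ge2$, for every power $\sg>0$ and at every frequency $0<\omega<1$, and the ground state is nondegenerate in the radial class. The result covers the cubic Soler model in $\R^3$, for which existence was proved by Cazenave and V\'azquez in 1986. For small $\omega$ we also find a second standing wave whose upper component is positive. Hence, in contrast with the scalar field equation, the number of nodes of that component does not determine the solution.
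\end{abstract}

\maketitle

\section{Introduction}

Berestycki and Lions \cite{bl} constructed infinitely many radial solutions for a large class of scalar field equations, and conjectured that for suitable nonlinearities such a solution is determined by its number of nodes. For the model equation
\begin{equation}\label{nls}
\Delta U-U+|U|^{p-1}U=0,\qquad U\in H^1(\R^n),
\end{equation}
the question now has a complete answer.

\medskip\noindent
{\bf The uniqueness theorems of Kwong \cite{kw} and Tang \cite{tang}.}
{\it Let $n\ge3$ and $1<p<(n+2)/(n-2)$. For each integer $k\ge0$, equation \eqref{nls} has exactly one radial solution with $U(0)>0$ and precisely $k$ zeros.}
\medskip

The case $k=0$ is due to Coffman \cite{cof} for $n=p=3$ and to Kwong in general. The case $k\ge1$ is due to Tang, after partial results in \cite{cgy,cls}. It has since been extended to logarithmic, bistable and double-power nonlinearities \cite{lsz,cw,chw,gjl}.

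The cubic case of \eqref{nls} is usually traced to a 1951 paper of Finkelstein, LeLevier and Ruderman \cite{flr}, whose real subject is a nonlinear \emph{spinor} field. The standard model of such a field is that of Soler \cite{sol},
\begin{equation}\label{dirac}
i\partial_t\psi=D_0\psi+\beta\psi-g(\psi^*\beta\psi)\,\beta\psi ,\qquad x\in\R^n .
\end{equation}
Here $D_0$ is the massless Dirac operator, $\beta$ is the Dirac mass matrix, and the mass has been scaled to one. We assume throughout that $g:\R\to\R$ is continuous and
\[
g(s)=s^\sg\quad\text{for } s\ge0,\qquad \sg>0 .
\]
The values of $g$ for $s<0$ will play no role. Soler's own model has $n=3$ and $g(s)=s$. In $\R^3$ one looks for standing waves
\[
\psi=e^{-i\omega t}\begin{pmatrix} v(r)\,\xi\\ i\,u(r)\,\frac{x\cdot\tau}{r}\,\xi\end{pmatrix},\qquad r=|x|,
\]
where $\tau$ is the triple of Pauli matrices and $\xi\in\mathbb C^2$ is a unit vector. There is a similar ansatz in every dimension \cite{bcbook}. It leads to the system
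\begin{equation}\label{sys}
\begin{cases}
u_r+\dfrac{n-1}{r}\,u=\big(g(s)-1+\omega\big)v,\\[4pt]
v_r=\big(g(s)-1-\omega\big)u,
\end{cases}
\qquad s=v^2-u^2,\qquad u(0)=0,\quad v(0)=\al .
\end{equation}
A solution of \eqref{sys} on $[0,\infty)$ is called a {\it ground state} if $u,v>0$ in $(0,\infty)$ and $(u,v)\to(0,0)$ as $r\to\infty$. Equation \eqref{nls}, with $p=2\sg+1$, is the nonrelativistic limit $\omega\to1$ of \eqref{sys}. In this limit $v$ is approximated by $(1-\omega)^{1/(2\sg)}U(\sqrt{2(1-\omega)}\,r)$ and $u$ by $-v_r/2$.

Ground states were computed numerically in \cite{sol}. The first existence proof applies to a class of nonlinearities, and for Soler's model it reads as follows.

\medskip\noindent
{\bf The existence theorem of Cazenave and V\'azquez \cite{cv}.}
{\it Let $n=3$, $g(s)=s$ and $0<\omega<1$. Then \eqref{sys} has a ground state, and it decays exponentially.}
\medskip

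Excited states were found by Balabane, Cazenave, Douady and Merle \cite{bcdm}. More general nonlinearities were treated by Merle \cite{me}, and a variational approach was developed by Esteban and S\'er\'e \cite{es}; see the survey \cite{els}. For $\omega$ close to $1$ and subcritical powers, solutions can be obtained by perturbation from \eqref{nls} \cite{ou,bc}, and they are then locally unique. A relativistic nucleon model is treated in the same limit in \cite{lrn}. To our knowledge, no counterpart of the theorems of Coffman and Kwong has been known for \eqref{sys} outside this perturbative setting, even when $n=3$ and $\sg=1$.

Our main result is this counterpart. It needs no restriction on the dimension, the power or the frequency.

\begin{theorem}\label{t1}
Let $n\ge2$, $\sg>0$ and $0<\omega<1$. Then \eqref{sys} has exactly one ground state. It is nondegenerate: the linearization of \eqref{sys} about it has no nontrivial bounded solution in $(0,\infty)$.
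\end{theorem}

The uniqueness statement follows from a description of all solutions for which $u$ is initially positive. Put
\[
\al_*=(1-\omega)^{1/(2\sg)} .
\]
For $\al=\al_*$ the solution is the constant $(0,\al_*)$, and for small $r>0$ the sign of $u$ is that of $\al-\al_*$. For $\al>0$, let $[0,r_{\max})$ be the largest interval on which the solution exists and $s>0$.

\begin{theorem}\label{t2}
Let $n\ge2$, $\sg>0$ and $0<\omega<1$. There is a number $\al_0>\al_*$ with the following properties.

(i) For $\al=\al_0$ the solution is the ground state. It satisfies $0<u<v$ in $(0,\infty)$ and
\begin{equation}\label{lim}
\lim_{r\to\infty}\frac uv=\sqrt{\frac{1-\omega}{1+\omega}},\qquad
\lim_{r\to\infty}\frac{v_r}{v}=-\sqrt{1-\omega^2}.
\end{equation}
There is $r_s\in[0,\frac{n-1}{2\omega})$ such that $s$ is nondecreasing on $[0,r_s]$ and strictly decreasing on $[r_s,\infty)$.

(ii) If $\al_*<\al<\al_0$, then $u$ changes sign in $(0,r_{\max})$.

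(iii) If $\al>\al_0$, then $r_{\max}<\infty$, $u>0$ in $(0,r_{\max})$, and $s$ tends to $0$ or to $\infty$ as $r\to r_{\max}$.
\end{theorem}

For \eqref{nls}, a positive radial solution is automatically decreasing, so one might expect the condition $u>0$ to follow from $v>0$. It does not, and it cannot be omitted from Theorem \ref{t1}.

\begin{theorem}\label{t3}
Let $n\ge2$ and $\sg>0$. For all sufficiently small $\omega>0$, system \eqref{sys} has an exponentially decaying solution such that $v>|u|$ on $[0,\infty)$ and $u$ changes sign exactly once. In particular, there are at least two decaying solutions with $v>0$.
\end{theorem}

Thus the conjecture of Berestycki and Lions is false for the Dirac equation if only the nodes of $v$ are counted. We expect that, for $n=3$ and $g(s)=s$, there is a unique decaying solution with $\al>\al_*$ for which $u$ and $v$ both have exactly $k\ge1$ positive zeros. We do not prove this. Nor do we consider standing waves outside the radial ansatz.

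Several features of the scalar problem are lost in \eqref{sys}. The energy $\int_0^sg-s+\omega(u^2+v^2)$ has derivative $2(n-1)u^2(g(s)-1-\omega)/r$, so it need not be monotone. Solutions can blow up at a finite radius. The Wronskians built from the scaling symmetry have derivatives that involve both components of the variation, so the usual Sturm comparisons do not apply.

Our proof is a shooting argument in the tradition of \cite{blp,cv}. As in \cite{kol,cof,kw,mc}, it rests on the variation of the solution with respect to $\al$. From Tang \cite{tang} we take the plan of dividing the half-line into phases and proving that the Wronskian $M$ of the solution and its variation stays positive, with a Pohozaev function supplying the decisive sign. What is new is the way this is done for a spinor. In hyperbolic coordinates for $(v,u)$, the function $M$ can be compared with the explicit function $r^ns^{\sg+1}$. The error in this comparison is a relativistic Pohozaev function $\Pi$, which is nonlinear in the usual conserved densities. We prove that $\Pi\ge0$ where it is needed by writing \eqref{sys} as an autonomous polynomial system in three variables.

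Section 2 collects the properties of radial solutions that we need. Section 3 reduces Theorems \ref{t1} and \ref{t2} to two conditions on the variation. These are derived in Section 4 from the sign of $\Pi$, which is established in Section 5. Theorem \ref{t3} is proved in Section 6. The identities used along the way are verified in the appendix.

\section{Properties of radial solutions}

\subsection{Hyperbolic coordinates}
For $\al>0$, the contraction principle applied to the integrated form of \eqref{sys} gives a unique solution near $r=0$. It is smooth as long as $s>0$, and it depends smoothly on $\al$ and $\omega$. We put
\[
j=n-1\ge1,\qquad \lm=\frac1\omega>1,\qquad q=\frac1{\sg+1},\qquad \rho=\frac{2\omega r}{j}.
\]
From now on a prime denotes $d/d\rho$, and $R$ is the value of $\rho$ corresponding to $r_{\max}$. On $[0,R)$ we write
\[
v=\sqrt s\,\cosh\frac\theta2,\qquad u=\sqrt s\,\sinh\frac\theta2,\qquad c=\cosh\theta,\qquad h=\sinh\theta,
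\]
\[
\ell=\log s,\qquad N=\lm g(s),\qquad S=\rho^js,\qquad b=c-\frac h\rho .
\]
Then \eqref{sys} becomes
\begin{equation}\label{hyp}
\theta'=j(b+N-\lm),\qquad \ell'=j\Big(\frac{c-1}\rho-h\Big),\qquad \theta(0)=0 .
\end{equation}
In particular
\begin{equation}\label{Sp}
S'=j\Big(\frac c\rho-h\Big)S=j\rho^j\Big(\frac{u^2+v^2}{\rho}-2uv\Big),
\end{equation}
and $z=u/v=\tanh(\theta/2)$ satisfies
\begin{equation}\label{z}
z'=\frac j2\Big[1+z^2-\frac{2z}\rho+(N-\lm)(1-z^2)\Big].
\end{equation}
The last expression in \eqref{Sp} is valid whatever the sign of $s$, and so is \eqref{z} as long as $v\neq0$. Letting $\rho\to0$ in \eqref{hyp}, and writing $b_0=b(0)$ and $N_0=N(0)$, we get
\begin{equation}\label{init}
\theta'(0)=1-b_0=\frac jn(N_0+1-\lm),\qquad j(N_0-\lm)=1-nb_0 .
\end{equation}
Since $(c-\rho h)^2=1-\rho^2+(h-\rho c)^2$, we also have
\begin{equation}\label{cs}
c-\rho h\ge\sqrt{1-\rho^2}\quad\text{for }0<\rho\le1,\qquad\text{with equality when } b=0 .
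\end{equation}
Finally, if $\rho\ge1$ and $\theta>0$, then $b>0$ and $\ell'<0$.

\subsection{Three classes of initial data}
Let $\al\ne\al_*$. Then $\theta'(0)\neq0$. Every zero of $\theta$ in $(0,R)$ is simple, because $\theta=\theta'=0$ at one point forces the solution to be constant. We call a zero {\it downward} if $\theta'<0$ there, and divide $(0,\infty)\setminus\{\al_*\}$ into the sets
\begin{gather*}
\cP=\{\al:\ \theta\text{ has a downward zero in }(0,R)\},\\
\cG=\{\al\notin\cP:\ R=\infty\},\qquad \cE=\{\al\notin\cP:\ R<\infty\}.
\end{gather*}

\begin{prop}\label{p1}
(i) If $\al\in\cG\cup\cE$, then $\theta>0$ near $R$.

(ii) If $\al\in\cG$, then $c\to\lm$ and $\ell'\to-j\sqrt{\lm^2-1}$ as $\rho\to\infty$, and \eqref{lim} holds.

(iii) The solution is a ground state if and only if $\al\in\cG$ and $\al>\al_*$.
\end{prop}

\begin{proof}
We first show that if $R=\infty$ and $\theta$ has one sign for large $\rho$, then $N$ cannot have a limit $N_\infty\in(0,\infty)$. Suppose it does. We have
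\[
\ell'=-2jz\,\frac{1-z/\rho}{1-z^2},
\]
so $\ell$ is eventually monotone, $|z|$ is integrable, and $\eta=N-N_\infty$ has the sign of $z$ for large $\rho$. As $z'$ is bounded, $z\to0$, and then \eqref{z} gives $N_\infty=\lm-1$. Hence
\[
z'=\tfrac j2\eta(1-z^2)+j(z-1/\rho)z,\qquad \eta'=-(2\sg jN_\infty+o(1))z .
\]
The ratio $\zeta=z/\eta$ therefore satisfies $\zeta'\ge\delta(1+\zeta^2)$ for large $\rho$, with some $\delta>0$. This is impossible on a half-line.

(i) Otherwise $\theta<0$ in $(0,R)$. Then $s$ increases and $v_r\le2|u|\le2v$, so $R=\infty$. Since $b\ge1$ when $\theta<0$, we must have $N\le\lm$; otherwise $\theta'\ge j$ from some point on. Thus $N$ has a finite positive limit, which has been excluded.

(ii) By (i), $N$ eventually decreases, and so $N\to0$. Then \eqref{z} reads
\[
z'=\tfrac j2\big[(\lm+1)z^2-(\lm-1)\big]+o(1).
\]
As $z$ stays in $(0,1)$, it must converge to the repelling root $\sqrt{(\lm-1)/(\lm+1)}$. The assertions follow from \eqref{sys} and \eqref{hyp}.

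(iii) If $\al\in\cG$ and $\al>\al_*$, then $\theta>0$ in $(0,\infty)$, and the solution is a ground state by (ii). Conversely, a ground state has $\al>\al_*$, and we need only show that $s>0$ everywhere. By \eqref{Sp}, $S$ increases on $(0,1]$, and $S'<0$ at any zero of $s$ in $(1,\infty)$. So if $s$ vanishes, then $z>1$ from that point on. Since $N\to0$, \eqref{z} then gives $z'\ge jz^2/2$ for large $\rho$, which is impossible.
\end{proof}

The next result gives two tests for membership in $\cE$. It uses the function
\begin{equation}\label{G}
G=\rho S(b-\lm+qN),\qquad G'=S\big[c-\lm+(1-\sg j)qN\big];
\end{equation}
see \eqref{aG}. The constants
\[
C_1=\sg+2+2\sg(2+j\sg),\qquad C_0=e^{\sg j/2}C_1
\]
do not depend on $\omega$.

\begin{prop}\label{p2}
Suppose that $\bar\rho\in(0,R)$, that $\theta(\bar\rho)>0$, and that $\theta$ has no downward zero in $(0,\bar\rho)$. Then $\al\in\cE$ provided one of the following holds at $\bar\rho$:

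(a) $\bar\rho\ge1$, $c>\lm(1+j\sg)$ and $G>0$;

(b) $\bar\rho\le1$ and $g(s)>C_0$.
\end{prop}

\begin{proof}
(a) As long as $G>0$ we have $\theta'>0$, so $b>0$ and $c>\lm(1+j\sg)$. At a first zero of $G$ we would have $qN=\lm-b<\lm$, and hence $G'>S(c-\lm-j\sg\lm)>0$, which is absurd. Thus $\theta$ increases on $[\bar\rho,R)$, and $\al\notin\cP$. Also $\al\notin\cG$, because $c$ does not tend to $\lm$.

(b) By \eqref{hyp} and \eqref{cs}, $\ell'\ge j(\sqrt{1-\rho^2}-1)/\rho\ge-j\rho$ for $\rho\le1$. Hence $N>\lm C_1$ between $\bar\rho$ and $\min\{1,R\}$, and $\theta$ cannot have a downward zero there. If $R\le1$, we are done.

Let $R>1$. For $\rho\ge1$, and as long as $N\ge2\lm$, we have $\theta'\ge jN/2$ and
\[
N'\ge-\sg jhN\ge-2\sg h\theta'=-2\sg c' .
\]
So $N+2\sg c$ does not decrease. It follows that $N>\lm(\sg+2)$ and $\theta'\ge j\lm$ until $c$ reaches $\lm(2+j\sg)$. At the first point $\rho\ge1$ with $c\ge\lm(2+j\sg)$ we therefore have $qN>\lm$, and (a) applies.
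\end{proof}

\begin{prop}\label{p3}
The sets $\cP$ and $\cE$ are open. The set $\cP$ contains a punctured neighborhood of $\al_*$, and $\cE$ contains all large $\al$. If $\al\in\cE$, then $s$ tends to $0$ or $\infty$ as $\rho\to R$.
\end{prop}

\begin{proof}
Clearly $\cP$ is open. Let $\al\in\cE$. If $N$ is bounded on $(0,R)$, then $(u,v)$ solves a linear system with bounded coefficients near $R$. It then has a nonzero limit at $R$, and this limit must satisfy $s=0$.

If $R\le1$, then $S$ increases by \eqref{Sp}, so $s\to\infty$, and Prop.\,\ref{p2}\,(b) applies at some $\bar\rho$ near $R$. If $R>1$, then $s$ decreases near $R$, so $s\to0$ and $\theta\to\infty$. In this case $b\ge h(1-1/\rho)\to\infty$, and Prop.\,\ref{p2}\,(a) applies. The hypotheses of Prop.\,\ref{p2} persist under small changes of $\al$, because $\theta'(0)\ne0$ and the zeros of $\theta$ are simple. Hence $\cE$ is open. Large $\al$ belong to $\cE$ by Prop.\,\ref{p2}\,(b) with $\bar\rho$ small.

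At $\al=\al_*$, the derivatives $\varphi=\partial_\al\theta$ and $\chi=\partial_\al\ell$ satisfy
\[
\chi'=-j\varphi,\qquad \chi''+\frac j\rho\chi'+j^2\sg(\lm-1)\chi=0,\qquad\chi(0)>0 .
\]
This is a Bessel equation, so $\varphi$ changes sign infinitely often. Since $\theta=(\al-\al_*)\varphi+o(|\al-\al_*|)$ on bounded intervals, $\theta$ has a downward zero for all $\al\neq\al_*$ close to $\al_*$.
\end{proof}

\subsection{The two phases of a ground state}
In this subsection the solution is a ground state, so $\theta>0$ and $c>\max\{1,b\}$ in $(0,\infty)$. The key observation is that $h/\rho=c-b$, so that $\rho$ can be eliminated from \eqref{hyp}. With $\theta'=j(b+N-\lm)$, we have (see the appendix)
\begin{equation}\label{poly}
\begin{cases}
hb'=(c-b)^2+(bc-1)\theta',\\
hc'=(c^2-1)\theta',\\
hN'=-\sg jN(c-1)(1+b).
\end{cases}
\end{equation}

\begin{prop}\label{p4}
There are numbers $0\le\rho_s\le\rho_b<1$ such that
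\[
\{\rho>0:\ b>-1\}=(\rho_s,\infty),\qquad \{\rho>0:\ b>0\}=(\rho_b,\infty).
\]
In particular, $N$ is nondecreasing on $[0,\rho_s]$, and $N'<0$ in $(\rho_s,\infty)$.
\end{prop}

\begin{proof}
We know that $b>0$ for $\rho\ge1$. Let $d\in\{0,-1\}$. At a point where $b=0$ we have $c^2=1/(1-\rho^2)$, and at a point where $b=-1$ we have $c+1=2/(1-\rho^2)$. By \eqref{poly}, at a point where $b=d$ the sign of $b'$ is that of
\[
\mu_d=\gamma_d(\rho)-j(N-\lm),\qquad \gamma_0=\frac1{1-\rho^2},\quad \gamma_{-1}=\frac2{1-\rho^2}+j .
\]
Suppose that $\{b>d\}$ has a bounded component $(\rho_1,\rho_2)$. On it $N$ decreases, so $\mu_d$ increases strictly. Also $\mu_d(\rho_2)\le0$. But $\mu_d(\rho_1)\ge0$. This is clear if $\rho_1>0$, while if $\rho_1=0$, then \eqref{init} gives $\mu_d(0)=n(b_0-d)\ge0$. This contradiction proves the first assertion, and the second follows from \eqref{poly}.
\end{proof}

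We call $(0,\rho_b]$ the {\it inner phase}, and $(\rho_b,\infty)$ the {\it outer phase}. The inner phase may be empty.

\begin{prop}\label{p5}
At every point of the outer phase where $\theta'>0$, we have $b'>0$.
\end{prop}

\begin{proof}
If $bc\ge1$, this is immediate from \eqref{poly}. Let $(\rho_1,\rho_2)$ be a component of the set $\{b>0,\ bc<1\}$. We show that $Y=hb'$ is positive on it. Differentiating the first equation of \eqref{poly} gives
\begin{equation}\label{Yp}
Y'=\big[c\theta'-2(c-b)-j(1-bc)\big]b'+\big[2(c-b)+b\theta'\big]c'-j(1-bc)N' .
\end{equation}
At a zero of $Y$ in $(\rho_1,\rho_2)$ we have $\theta'=(c-b)^2/(1-bc)>0$, so $c'>0$. As $N'<0$, it follows that $Y'>0$ there. Therefore, if $Y\le0$ somewhere in $(\rho_1,\rho_2)$, then $Y<0$ in a right neighborhood of $\rho_1$, and in particular $b(\rho_1)>0$.

If $\rho_1>0$, this forces $bc=1$ at $\rho_1$, and then $Y(\rho_1)=(c-b)^2>0$, a contradiction. If $\rho_1=0$, then $Y(0)=0$, and by \eqref{init} the first bracket in \eqref{Yp} tends to $-n(1-b_0)<0$. All three terms of \eqref{Yp} are then positive for small $\rho>0$. This contradicts $Y<0$.
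\end{proof}

\section{Reduction of Theorems \ref{t1} and \ref{t2} to the variation}

Along a ground state, let
\[
\varphi=\partial_\al\theta,\qquad \chi=\partial_\al\ell,\qquad
M=S\varphi=2\rho^j\big(v\,\partial_\al u-u\,\partial_\al v\big).
\]
Differentiating \eqref{hyp} with respect to $\al$ and using \eqref{Sp}, we obtain
\begin{equation}\label{var}
M'=j\sg NS\chi,\qquad \chi'=-jb\,\frac MS,\qquad M(0)=0,\quad\chi(0)=\frac2\al>0 .
\end{equation}
We compare $M$ with $M_0=\rho NS$, a constant multiple of $r^ns^{\sg+1}$. Its derivative is
\begin{equation}\label{w}
M_0'=wNS,\qquad w=1-\sg j+(\sg+1)j(c-\rho h).
\end{equation}
The comparison is measured by
\begin{equation}\label{Z}
Z=j\sg M_0\chi-wM=\rho M_0\Big(\frac M{M_0}\Big)' .
\end{equation}

\begin{lemma}\label{red}
Suppose that every ground state satisfies the following conditions:

(a) $M>0$ in $(0,\infty)$;

(b) $\liminf_{\rho\to\infty}Z>0$.

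\noindent Then Theorems \ref{t1} and \ref{t2} hold.
\end{lemma}

\begin{proof}
Let $\bar\al$ be the initial value of a ground state. We first show that all $\al$ slightly smaller than $\bar\al$ lie in $\cP$, and all $\al$ slightly larger lie in $\cE$.

Define $\theta_\infty>0$ by $\cosh\theta_\infty=\lm$, and let $I=[\theta_\infty/2,2\theta_\infty]$. Write \eqref{hyp} as
\[
\theta'=A(\rho,\theta)+jN,\qquad \ell'=B(\rho,\theta).
\]
There are $\kappa,C>0$ and $\rho_1>1$ such that, for $\rho\ge\rho_1$ and $\theta\in I$,
\[
A_\theta\ge2\kappa,\qquad |B_\theta|\le C,\qquad A(\rho,2\theta_\infty)>0 .
\]
Choose $L$ with $C/L<\min\{\kappa,\,j\sqrt{\lm^2-1}\}$. Then choose $\varepsilon>0$ with $j\sg\varepsilon L\le\kappa$ and $\cosh(\theta_\infty/2)+\varepsilon<\lm$. Increasing $\rho_1$, we may assume that for $\rho\ge\rho_1$ the ground state has $N<\varepsilon$ and $\theta$ in the interior of $I$.

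Consider two solutions with $\theta\in I$ and $N<\varepsilon$ at some $\rho\ge\rho_1$, and denote their differences by $\Delta\theta$ and $\Delta\ell$. If $|\Delta\ell|\le L\Delta\theta$, then
\begin{equation}\label{cone}
(\Delta\theta)'\ge2\kappa\Delta\theta-j\sg\varepsilon|\Delta\ell|\ge\kappa\Delta\theta,\qquad
|(\Delta\ell)'|\le C\Delta\theta .
\end{equation}
Since $C<L\kappa$, the cone $|\Delta\ell|<L\Delta\theta$ is forward invariant as long as both angles stay in $I$, and $\Delta\theta$ grows exponentially in it. The same is true of the variation $(\varphi,\chi)$.

The variation does enter this cone. Otherwise, by (a), we would have $0<\varphi\le|\chi|/L$ for all $\rho\ge\rho_1$. Then $|\chi'|\le(C/L)|\chi|$, and both $\varphi$ and $\chi$ would be $O(e^{C\rho/L})$. But $S'/S\to-j\sqrt{\lm^2-1}$ and $w=O(\rho)$, so \eqref{Z} would give $Z\to0$, contrary to (b). Fix $\rho_2\ge\rho_1$ at which $|\chi|<L\varphi$.

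Let $\al$ be close to $\bar\al$. Then $\theta>0$ on $(0,\rho_2]$, and at $\rho_2$ we have $\theta\in I$ and $N<\varepsilon$. If $\al>\bar\al$, the difference between this solution and the ground state lies in the cone at $\rho_2$. So $\theta$ leaves $I$ through $2\theta_\infty$. It cannot come back, since $A(\rho,2\theta_\infty)>0$. Hence $\al$ is neither in $\cP$ nor in $\cG$, that is, $\al\in\cE$. If $\al<\bar\al$, the opposite difference lies in the cone, and $\theta$ leaves $I$ through $\theta_\infty/2$. After that
\[
\theta'\le j\big(\cosh(\theta_\infty/2)+\varepsilon-\lm\big)<0
\]
until $\theta$ vanishes, so $\al\in\cP$.

By Prop.\,\ref{p3}, the disjoint open sets $\cP$ and $\cE$ both meet $(\al_*,\infty)$. Hence $\cG$ meets this interval, and a ground state exists by Prop.\,\ref{p1}\,(iii). The set $\cG\cap(\al_*,\infty)$ is relatively closed, and we have just shown that its points are isolated. If it had two consecutive points, the interval between them would be covered by $\cP$ and $\cE$ and would meet both, which is impossible. So it consists of one point $\al_0$, and
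\[
(\al_*,\al_0)\subset\cP,\qquad(\al_0,\infty)\subset\cE .
\]
Together with Props.\,\ref{p1}, \ref{p3} and \ref{p4}, this proves Theorem \ref{t2} and the uniqueness in Theorem \ref{t1}.

For $\rho\ge\rho_2$ the variation stays in the cone, so $|M'|\le j\sg LNM$ by \eqref{var}. As $N$ is integrable, $M$ has a positive limit. Since $(u,v)$ decays exponentially, the formula for $M$ shows that $(\partial_\al u,\partial_\al v)$ is unbounded. A solution of the linearized system that is bounded near $r=0$ is determined by the value of its second component at $0$, so it is a multiple of $(\partial_\al u,\partial_\al v)$. This proves nondegeneracy.
\end{proof}

\section{The variation in the two phases}

Throughout Sections 4 and 5 the solution is a ground state. The derivative of $Z$ turns out to be a multiple of $M$: by \eqref{aZ},
\begin{equation}\label{Zp}
Z'=j(\sg+1)\rho\,\Pi\,M,\qquad \Pi=c-b+jb\,(b-\lm+qN).
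\end{equation}
In the nonrelativistic limit $\rho S\Pi$ reduces, up to a constant factor, to the classical Pohozaev function of \eqref{nls}, and for this reason we call $\Pi$ the Pohozaev function. In Section 5 we prove

\begin{prop}\label{poh}
We have $\Pi\ge0$ in the outer phase, and $\Pi>0$ for large $\rho$.
\end{prop}

In the inner phase we do not need the sign of $\Pi$, because there the system \eqref{var} is cooperative.

\begin{lemma}\label{inner}
If $\rho_b>0$, then $M>0$ in $(0,\rho_b]$ and $Z(\rho_b)\ge0$.
\end{lemma}

\begin{proof}
Since $b\le0$ in $(0,\rho_b]$, \eqref{var} shows that $M$ and $\chi$ are positive and nondecreasing there. Consequently
\[
M(\rho_b)\le j\sg\,\chi(\rho_b)\int_0^{\rho_b}NS\,d\rho .
\]
As $b(\rho_b)=0$, \eqref{cs} shows that $w(\rho)\ge w(\rho_b)$ for $\rho\le\rho_b$. So \eqref{w} gives
\[
M_0(\rho_b)\ge w(\rho_b)\int_0^{\rho_b}NS\,d\rho .
\]
If $w(\rho_b)>0$, these two inequalities give $wM\le j\sg M_0\chi$ at $\rho_b$. If $w(\rho_b)\le0$, the same inequality is trivial.
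\end{proof}

\begin{proof}[Verification of conditions (a) and (b) of Lemma \ref{red}]
We have $Z(\rho_b)\ge0$, and $M>0$ in a right neighborhood of $\rho_b$. This follows from Lemma \ref{inner} if $\rho_b>0$, and from \eqref{var} and $Z(0)=0$ if $\rho_b=0$. As long as $M$ remains positive, \eqref{Zp} and Prop.\,\ref{poh} show that $Z$ is nondecreasing. Then $Z\ge0$, and $M/M_0$ is nondecreasing by \eqref{Z}. Hence $M$ never vanishes, which is (a). Since $\Pi>0$ for large $\rho$, the nonnegative function $Z$ is eventually strictly increasing, which gives (b).
\end{proof}

\section{Positivity of the Pohozaev function}

\subsection{The derivative of $\Pi$ at its zeros}
In the outer phase we put
\begin{equation}\label{KEy}
K=j\lm+1-jqN,\qquad E=j\sg qN=\sg(j\lm+1-K),\qquad y=b(K-jb).
\end{equation}
Then $E>0$, and $K'>0$ by Prop.\,\ref{p4}. Moreover
\begin{equation}\label{Piy}
\Pi=c-y=c-b+b(\theta'-E),\qquad \theta'=E+1-\frac yb .
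\end{equation}
Define
\begin{equation}\label{T}
T=E(1-jb^2)+1-y^2+\Big(jb-\frac yb\Big)(1-b^2).
\end{equation}
It is shown in the appendix that
\begin{equation}\label{Pip}
h\Pi'=\frac{c-b}{b}\,T\qquad\text{at every zero of $\Pi$ in the outer phase.}
\end{equation}

By \eqref{KEy}, $T$ is a polynomial in $b$ and $K$. Its sign is governed by the quadratic
\[
\Gamma(b)=(\sg j-1)b^2-\sg(j\lm+1)b+\sg+1 .
\]
Indeed, with $X=y-1$ we have $bE=1-b^2-\Gamma(b)-\sg X$, and hence
\begin{equation}\label{T2}
bT=(jb^2-1)\big(\Gamma(b)+\sg X\big)-X\big(bX+2b+1-b^2\big).
\end{equation}
Since $\Gamma(0)>0$ and $\Gamma(1)=\sg j(1-\lm)<0$, there is a unique zero $b_*\in(0,1)$ of $\Gamma$, and
\begin{equation}\label{Gam}
\Gamma(b)=(b_*-b)\Big(\frac{\sg+1}{b_*}-(\sg j-1)b\Big),\qquad (\sg j-1)b_*<\sg+1 .
\end{equation}
The inequality in \eqref{Gam} restates $\Gamma(1)<0$. We also set
\[
\bar b=j^{-1/2}\le1,\qquad K_*=jb_*+\frac1{b_*} .
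\]

\subsection{An algebraic lemma}
In the next lemma $b$ and $K$ are independent real variables, and $E=\sg(j\lm+1-K)$, $y=b(K-jb)$ and $T$ are regarded as functions of them.

\begin{lemma}\label{alg}
Suppose that $b>0$, $y>\max\{1,b\}$, $E>0$ and $T\ge0$. Then $b$ lies strictly between $b_*$ and $\bar b$. Moreover:

(i) if $\bar b<b_*$, then $K<K_*$;

(ii) if $b_*<\bar b$, then $E+1-y/b>0$, $\ \partial_bT<0$ and $\partial_KT<0$.
\end{lemma}

\begin{proof}
Note that $X=y-1>0$. If $b\ge1$, then $jb\ge1/b$ and $y>b$, so \eqref{T} gives
\[
T\le1-y^2+(y-1)\Big(b-\frac1b\Big)<0 .
\]
If $b\le\min\{b_*,\bar b\}$, then $\Gamma(b)\ge0$ and $jb^2\le1$, so $T<0$ by \eqref{T2}.

Next let $\max\{b_*,\bar b\}\le b<1$. By \eqref{T2}, $bT<\Lambda(X)$, where
\[
\Lambda(X)=(jb^2-1)\big(\Gamma(b)+\sg X\big)-X(2b+1-b^2)
\]
is affine in $X$, and $\Lambda(0)\le0$. The condition $E>0$ means that $X<X_1$, where
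\[
X_1=\frac{1-b^2-\Gamma(b)}\sg=(j\lm+1)b-jb^2-1\ge(1-b)(jb-1).
\]
At $X_1$ we find
\begin{align*}
\Lambda(X_1)&=(jb^2-1)(1-b^2)-X_1(2b+1-b^2)\\
&\le(1-b)\big[(jb^2-1)(1+b)-(jb-1)(2b+1-b^2)\big]\\
&=-b(1-b)^2\big(j(1+2b)-1\big)<0 .
\end{align*}
Hence $\Lambda(X)\le0$, and again $T<0$. This proves that $b$ lies strictly between $b_*$ and $\bar b$.

(i) Here $\bar b<b<b_*$. Suppose that $K\ge K_*$. Then
\[
X\ge b(K_*-jb)-1=(b_*-b)\Big(jb-\frac1{b_*}\Big)\ge\frac{(b_*-b)(jb^2-1)}b .
\]
Let $V=\sg+1-(\sg j-1)b^2$. By \eqref{Gam} we have $V>0$ and $\Gamma(b)\le(b_*-b)V/b$. Therefore $(jb^2-1)\Gamma(b)\le XV$, and \eqref{T2} gives
\[
bT=(jb^2-1)\Gamma(b)-X\big(V+2b(1-b)+bX\big)<0 .
\]
This is a contradiction, so $K<K_*$.

(ii) Here $0<1-jb^2<1$. Since $-\Gamma(b)-\sg X=bE-(1-b^2)$, the inequality $T\ge0$ and \eqref{T2} imply
\[
bE-(1-b^2)\ge X(2b+1-b^2)\ge X>0 .
\]
It follows that $bE+b-y\ge b-b^2>0$, which is the first assertion. Writing
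\[
T=E(1-jb^2)+1-y^2+(2jb-K)(1-b^2),
\]
and using $\partial_by=K-2jb=y/b-jb$, we compute
\begin{align*}
\partial_KT&=-\sg(1-jb^2)-2by-(1-b^2),\\
\partial_bT&=-2j\big(bE-(1-b^2)\big)-2(y-b)\Big(\frac yb-jb\Big).
\end{align*}
Both are negative, since $y>1>jb^2$.
\end{proof}

\subsection{The case $\bar b\le b_*$}

\begin{lemma}\label{caseA}
If $\bar b\le b_*$, then $T<0$ at every zero of $\Pi$ in the outer phase.
\end{lemma}

\begin{proof}
Suppose that $\Pi=0$ and $T\ge0$ at $\rho_2>\rho_b$. At this point $y=c>\max\{1,b\}$, so Lemma \ref{alg} gives $\bar b<b<b_*$ and $K<K_*$. Define $N_*$ by
\begin{equation}\label{Nstar}
j(N_*-\lm)=1-nb_* .
\end{equation}
From $\Gamma(b_*)=0$ we get $j\lm+1-jqN_*=K_*$; see \eqref{aK}. Thus $N(\rho_2)>N_*$.

In fact $N>N_*$ on all of $[0,\rho_2]$. If $\rho_s=0$, this holds because $N$ decreases. If $\rho_s>0$, then $b_0\le-1<b_*$, so $N_0>N_*$ by \eqref{init}. By Prop.\,\ref{p4}, the minimum of $N$ on $[0,\rho_2]$ is attained at an endpoint, and the claim follows.

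Now consider the function obtained from $\rho S\Pi$ by freezing the factor $b$ at $b_*$:
\[
F=Sh+jb_*G=\rho S\big[c-b+jb_*(b-\lm+qN)\big].
\]
It vanishes at $\rho=0$, and by \eqref{aF},
\[
F'=jS\Big[(c-1)(N-\lm+b_*)+(N-N_*)\big(1-q(\sg j-1)b_*\big)\Big].
\]
On $(0,\rho_2]$ we have $N-\lm+b_*>N_*-\lm+b_*=(1-b_*)/j>0$. Also $q(\sg j-1)b_*<1$ by \eqref{Gam}. Hence $F'>0$ there, and $F(\rho_2)>0$. On the other hand, $\Pi(\rho_2)=0$ and $0<b<b_*$ give
\[
F(\rho_2)=\rho S(c-b)\Big(1-\frac{b_*}b\Big)<0 .
\]
This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{poh}}
As $\rho\to\infty$ we have $b\to\lm>1$. By Lemma \ref{alg} and \eqref{Pip}, $\Pi'<0$ at every large zero of $\Pi$. So $\Pi$ has one strict sign for large $\rho$. If it were negative, \eqref{Piy} would give $\theta'<E-h/(b\rho)$. This is impossible, because $E$ is integrable, $h/b$ has a positive limit, and $\theta$ converges. Hence $\Pi>0$ for large $\rho$.

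Suppose that $\Pi<0$ somewhere in the outer phase, and let $(\rho_1,\rho_2)$ be a component of $\{\rho>\rho_b:\ \Pi<0\}$. Then $\rho_2<\infty$, $\Pi(\rho_2)=0$ and $\Pi'(\rho_2)\ge0$. By \eqref{Pip}, $T\ge0$ at $\rho_2$. Lemma \ref{caseA} therefore shows that $b_*<\bar b$.

On $(\rho_1,\rho_2]$ we have $y\ge c>\max\{1,b\}$. At any point of this interval where $T\ge0$, Lemma \ref{alg}\,(ii) and \eqref{Piy} give $\theta'>0$, and then $b'>0$ by Prop.\,\ref{p5}. Since also $K'>0$, at such a point
\[
T'=\partial_bT\cdot b'+\partial_KT\cdot K'<0 .
\]
Going backward from $\rho_2$, we conclude that $T$ is positive and decreasing in $(\rho_1,\rho_2)$. In particular
\begin{equation}\label{Tpos}
\lim_{\rho\downarrow\rho_1}T>0 .
\end{equation}

Suppose first that $\rho_1>0$. Then $\rho_1>\rho_b$, because $\Pi=c>0$ wherever $b=0$. So $\Pi(\rho_1)=0$ and $\Pi'(\rho_1)\le0$, and \eqref{Pip} gives $T\le0$ at $\rho_1$. This contradicts \eqref{Tpos}.

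Suppose next that $\rho_1=0$. At $\rho=0$ we have $y\ge c=1$, and so $b_0>0$. By \eqref{init} and \eqref{Piy}, $E=y/b-b$ at this point. Substituting in \eqref{T} gives
\[
T=1-y^2-(j-1)b(y-1)\le0\qquad\text{at }\rho=0,
\]
which again contradicts \eqref{Tpos}. This proves Prop.\,\ref{poh}, and with it Theorems \ref{t1} and \ref{t2}. \qed

\section{A second solution with positive upper component}

We prove Theorem \ref{t3} by perturbing from $\omega=0$. In this section we return to the variable $r$ and write $g$ for $g(s)$. For $\omega=0$, system \eqref{sys} gives
\begin{equation}\label{om0}
\begin{gathered}
(r^ju)_r=r^j(g-1)v,\qquad v_r=(g-1)u,\\
z_r=(g-1)(1-z^2)-\frac{jz}r,\qquad \ell_r=\frac{2jz^2}{r(1-z^2)}\ge0 .
\end{gathered}
\end{equation}
So $s$ is nondecreasing, and $r_{\max}=\infty$ whenever $s$ is bounded.

\begin{lemma}\label{zero}
Let $\omega=0$, and let $\al>0$ be sufficiently small. Then $s\to\infty$ as $r\to r_{\max}$. The function $u$ has exactly one zero in $(0,r_{\max})$, and $u_r>0$ there.
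\end{lemma}

\begin{proof}
Fix $z_1\in(0,1)$ with $(1-z_1^2)^\sg<1/2$. Fix $r_1$ so large that $\gamma=(1-z_1^2)/2-j/r_1$ is positive, and put $r_2=r_1+1/\gamma$. Let $\al$ be so small that $(\al e^{r_2})^{2\sg}<1/2$.

Suppose that $g\le1$ for all $r$. Then $r_{\max}=\infty$, $u<0$, and $0\le v_r\le v$. Since $\ell$ is bounded, $z\to0$ along a sequence $r\to\infty$. Along it $v^2=s/(1-z^2)$ has a limit not exceeding $1$, so $v\le1$ everywhere. By \eqref{om0},
\[
z_r\le-\gamma\qquad\text{whenever } r\ge r_1,\quad -z_1\le z\le0,\quad g\le1/2 .
\]
On $[0,r_2]$ we have $v\le\al e^{r_2}$ and hence $g<1/2$. So $z\le-z_1$ at some point of $[r_1,r_2]$. At any later point where $z=-z_1$ we have $s\le1-z_1^2$, hence $g<1/2$ and $z_r<0$. Thus $z\le-z_1$ for all $r\ge r_2$, a contradiction.

Therefore $g\ge1+\delta$ from some point on, with $\delta>0$. If $s$ were bounded, \eqref{om0} would give $z\ge1/2$ for large $r$. Then $\ell_r\ge j/(2r)$, and $s$ would be unbounded after all. So $s\to\infty$. While $u\le0$ and $g\ge1$, the function $v$ does not increase and $s\le v^2$ stays bounded. Hence $u$ becomes positive. Finally, $r^ju$ decreases while $g<1$ and increases once $g>1$, so its positive zero is unique and simple.
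\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $\al_1<1$ for which Lemma \ref{zero} holds. Choose $\bar r$ such that the corresponding solution with $\omega=0$ has $u>0$ and $g>C_0$ at $\bar r$. Now let $\omega>0$ be small. Then $\al_1<\al_*$ and $\bar\rho=2\omega\bar r/j<1$. By continuous dependence, the solution with $v(0)=\al_1$ has no downward zero of $\theta$ in $(0,\bar\rho)$, and has $\theta>0$ and $g>C_0$ at $\bar\rho$. As $C_0$ does not depend on $\omega$, Prop.\,\ref{p2}\,(b) gives $\al_1\in\cE$.

By Prop.\,\ref{p3}, the interval $[\al_1,\al_*)$ meets both of the disjoint open sets $\cE$ and $\cP$. It therefore contains a point of $\cG$. The corresponding solution has $v>|u|$ on $[0,\infty)$, and decays exponentially by Prop.\,\ref{p1}\,(ii). Its angle $\theta$ is negative near $0$, is positive for large $\rho$, and has no downward zero. Hence $u$ changes sign exactly once.
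\end{proof}

\appendix
\section{Functions and identities}

Table 1 lists the functions used in the proofs. The computations below use only \eqref{hyp} and the relations $c^2-h^2=1$, $h/\rho=c-b$ and $1-q=\sg q$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Name & Definition & Derivative in $\rho$\\ \hline
$S$ & $\rho^js$ & $j(c/\rho-h)S$\\ \hline
$G$ & $\rho S(b-\lm+qN)$ & $S[c-\lm+(1-\sg j)qN]$\\ \hline
$F$ & $Sh+jb_*G$ & \eqref{aF}\\ \hline
$\Pi$ & $c-b+jb(b-\lm+qN)$ & \eqref{Pip}, at its zeros\\ \hline
$M$ & $S\,\partial_\al\theta$ & $j\sg NS\chi$\\ \hline
$M_0$ & $\rho NS$ & $wNS$\\ \hline
$Z$ & $j\sg M_0\chi-wM$ & $j(\sg+1)\rho\Pi M$\\ \hline
\end{tabular}
\medskip
\caption{The auxiliary functions.}
\end{table}

\subsection{The equations of motion}
From \eqref{sys}, with $u^2+v^2=sc$ and $2uv=sh$, we get
\begin{align*}
s_r&=-4\omega uv+\frac{2ju^2}r=s\Big[\frac{j(c-1)}r-2\omega h\Big],\\
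\theta_r&=\frac{2(vu_r-uv_r)}s=2(g-1)+2\omega c-\frac{jh}r .
\end{align*}
Multiplying by $dr/d\rho=j/(2\omega)$ gives \eqref{hyp}. Next, $b'=(h-c/\rho)\theta'+h/\rho^2$, and
\[
h\Big(\frac c\rho-h\Big)=1-bc,\qquad h\Big(\frac{c-1}\rho-h\Big)=-(c-1)(1+b).
\]
These relations give \eqref{poly}.

\subsection{Functions of Pohozaev type}
Put $a=c/\rho-h$, so that
\[
S'=jaS,\qquad \rho N'=\sg jN(\rho a-1),\qquad (\rho b)'=c-\rho a\theta' .
\]
Then
\begin{equation}\label{aG}
\begin{aligned}
G'/S&=j\rho a(b-\lm+qN)+c-j\rho a(b+N-\lm)-\lm+qN+q\sg jN(\rho a-1)\\
&=c-\lm+(1-\sg j)qN .
\end{aligned}
\end{equation}
Similarly, $(Sh)'=S(jah+c\theta')=jS[1+c(N-\lm)]$. Hence $F'=jSf(c,N)$, where
\[
f(c,N)=1+c(N-\lm)+b_*\big[c-\lm+(1-\sg j)qN\big].
\]
Substituting \eqref{Nstar}, we find $j(\sg+1)f(1,N_*)=n\Gamma(b_*)=0$. Therefore
\begin{equation}\label{aF}
F'=jS\Big[(c-1)(N-\lm+b_*)+(N-N_*)\big(1-q(\sg j-1)b_*\big)\Big].
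\end{equation}
The equation $\Gamma(b_*)=0$ also says that $\sg(j\lm+1)=(\sg j-1)b_*+(\sg+1)/b_*$. So
\begin{equation}\label{aK}
j\lm+1-jqN_*=q\big[\sg(j\lm+1)+nb_*\big]=jb_*+\frac1{b_*}=K_* .
\end{equation}

\subsection{The comparison identity}
Differentiating \eqref{hyp} in $\al$ gives $\varphi'=-ja\varphi+j\sg N\chi$ and $\chi'=-jb\varphi$, from which \eqref{var} follows. Also
\[
\frac{\rho M_0'}{M_0}=1+\sg j(\rho a-1)+j\rho a=w,\qquad w'=-(\sg+1)j(\rho b\theta'+h).
\]
Since $j\sg M_0'\chi=wM'$, we obtain
\begin{equation}\label{aZ}
\begin{aligned}
Z'&=j\sg M_0\chi'-w'M=jM\big[(\sg+1)(\rho b\theta'+h)-j\sg\rho Nb\big]\\
&=j(\sg+1)\rho M\big[c-b+b(\theta'-j\sg qN)\big]=j(\sg+1)\rho\,\Pi M .
\end{aligned}
\end{equation}

\subsection{The derivative of $\Pi$}
Write $\Pi=c+jb^2-Kb$. By \eqref{poly}, $hK'=jE(c-1)(1+b)$. At a zero of $\Pi$ with $b>0$ we have $y=c$, and so
\[
2jb-K=jb-\frac cb,\qquad \theta'=E-\frac{c-b}b,\qquad hb'=(bc-1)E+\frac{(c-b)(1-b^2)}b .
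\]
Therefore
\begin{align*}
h\Pi'&=(c^2-1)\theta'+\Big(jb-\frac cb\Big)hb'-jbE(c-1)(1+b)\\
&=E\Big[c^2-1+\Big(jb-\frac cb\Big)(bc-1)-jb(c-1)(1+b)\Big]\\
&\qquad+\frac{c-b}b\Big[1-c^2+\Big(jb-\frac cb\Big)(1-b^2)\Big].
\end{align*}
The coefficient of $E$ simplifies to $(c-b)(1-jb^2)/b$. This proves \eqref{Pip}.

\end{document}
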